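\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
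\DeclareMathOperator{\ord}{ord}

\title[Orthogonality beyond the conductor]{Orthogonality of Fourier coefficients on $\mathrm{GL}(n)$ beyond the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jana proved that the Hecke eigenvalues $\lambda_\pi(m)$ and $\lambda_\pi(n)$ are orthogonal over the generic spectrum of $\PGL_r(\Z)$ of analytic conductor up to $X$, as long as $m,n\ll X$. For $r\ge 10$ we prove asymptotic orthogonality for $m,n\le X^{21/5-\epsilon}$, and we show that any larger exponent would improve the Kim--Sarnak bound for $\PGL_3(\Z)$. We reach the size $X^{r-1}$ of the family unconditionally for $r=3,4$, and for all $r$ under the Ramanujan conjecture. Conversely, that range for all $r$ implies the Ramanujan conjecture at the finite places in level one. A stronger density estimate for non-tempered forms follows. The proof bounds the off-diagonal part of the Kuznetsov formula by the number of short vectors in a random lattice, which is controlled by the spectra of smaller general linear groups.
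\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Fourier coefficients $\lambda_\pi(m)$ and $\lambda_\pi(n)$ are expected to become orthogonal as $\pi$ runs through a large family. The strength of the applications depends on how large $m$ and $n$ may be. Consider the automorphic representations for $\PGL_r(\Z)$ of analytic conductor $C(\pi)\le X$, a family of size about $X^{r-1}$. Using the analytic newvectors of \cite{JN}, Jana \cite{J1} proved exact orthogonality for indices up to a small multiple of $X$. In that range the Kuznetsov formula has no off-diagonal terms. This article studies what happens once those terms are present.

\subsection{Main Theorems}
Let $r\ge 3$, $G:=\PGL_r(\R)$ and $\Gamma:=\PGL_r(\Z)$. As in \cite{J1}, we write $\hat\X_\gen$ for the generic spectrum of $\Gamma\backslash G$, $d\mu_\aut$ for its Plancherel measure, and $\ell(\pi)$ for the harmonic weight, which is $\asymp L(1,\pi,\mathrm{Ad})$ for cuspidal $\pi$. We keep Jana's weight $J_X(\pi)\ge 0$, recalled in \S\ref{weight}. It is $\gg 1$ for $C(\pi)\le X$, and we shall see that it decays rapidly for larger conductors. For $m,n\in\N^{r-1}$ put
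$$\Delta_X(m,n):=\int_{\hat\X_\gen}\overline{\lambda_\pi(m)}\lambda_\pi(n)\frac{J_X(\pi)}{\ell(\pi)}d\mu_\aut(\pi)\bigg/\int_{\hat\X_\gen}\frac{J_X(\pi)}{\ell(\pi)}d\mu_\aut(\pi).$$
The denominator is $\asymp X^{r-1}$. We identify an integer $m$ with $(m,1,\dots,1)$, so that $L(s,\pi)=\sum\lambda_\pi(m)m^{-s}$. For general tuples we write
\begin{equation}\label{tuples}
\begin{gathered}
d_a:=m_a\cdots m_{r-1},\qquad \tilde m:=\diag(d_1,\dots,d_{r-1},1),\\
m^\flat:=d_2,\qquad \rho:=(\det\tilde n/\det\tilde m)^{1/r}.
\end{gathered}
\end{equation}

\subsection{Orthogonality of Fourier coefficients}
In this notation \cite[Theorem 1]{J1} says that $\Delta_X(m,n)=\delta_{m=n}$ if $\min(m_1m^\flat\rho,\,n_1n^\flat/\rho)$ is at most a small multiple of $X$. For integers $m\asymp n$ this means $m,n\ll X$. Define $A_r$ by
$$\begin{array}{c|cccccc}
r&3&4,5,6&7&8&9&\ge 10\\ \hline
A_r&2&3&42/13&7/2&42/11&21/5
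\end{array}$$

\begin{theorem}\label{main}
For $r\ge 3$ and integers $1\le m\le n\le X^{A_r}$ we have
\begin{equation}\label{main-1}
\Delta_X(m,n)=\delta_{m=n}+O\big(n^{1/A_r}X^{-1+\epsilon}\big).
\end{equation}
If $r\ge 10$ then, more precisely,
\begin{equation}\label{main-2}
\Delta_X(m,n)=\delta_{m=n}+O\big((n/m)^{1/2r}X^{-1+\epsilon}+n^{5/7}X^{-3+\epsilon}\big).
\end{equation}
\end{theorem}

The closest earlier result beyond the diagonal range is in the level aspect. For $\Gamma_0(q)$ with $q$ prime, Blomer \cite[Theorem 2]{B} proved the expected upper bound for the mean square of $\lambda_\pi(m)$ when $m\ll q^2$; see also \cite{BBM} for $r=3$. Our proof applies to $\Gamma_0(q)$ for every $q$ (Remark \ref{level}), and gives an asymptotic formula for $m\le q^{A_r-\epsilon}$. For families ordered by spectral parameters we refer to \cite{MT, GSW} for orthogonality and to \cite{AJ} for mean square bounds.

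The exponents come from bounds towards Ramanujan on smaller groups. Let $0=\theta_1\le\theta_2\le\dots<1/2$ be such that the parameters of $L_p(s,\sigma)$ are bounded by $p^{\theta_j}$, for all primes $p$ and all unitary cuspidal representations $\sigma$ of $\GL_j(\A_\Q)$. By \cite{KS, BB, LRS, MS} we may take
\begin{equation}\label{theta}
\theta_2=\tfrac7{64},\quad\theta_3=\tfrac5{14},\quad\theta_4=\tfrac9{22},\quad\theta_j=\tfrac12-\tfrac1{j^2+1}\quad(j\ge 5).
\end{equation}
With $j_0:=\lfloor(r-1)/2\rfloor$ and $s_j:=\max\big(1,\frac{j+1}{r-2j}\big)$, put
$$E(M,Z):=\sum_{j=1}^{j_0}M^{2\theta_j-1}\Big(\frac M{Z^j}\Big)^{s_j}+\frac M{Z^{j_0+1}}.$$
For $j\le(r-1)/3$ the $j$-th term is simply $M^{2\theta_j}Z^{-j}$.

\begin{theorem}\label{general}
Let $m,n\in\N^{r-1}$, and suppose that $Z:=X/(\rho m^\flat)$ and $Z':=\rho X/n^\flat$ are at least $1$. Then
$$|\Delta_X(m,n)-\delta_{m=n}|^2\ll(Xm_1n_1)^\epsilon(\rho+\rho^{-1})E(m_1,Z)E(n_1,Z').$$
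\end{theorem}

For example, when $m=n$ and $r\ge10$, Jana's condition $m_1\ll X/m^\flat$ is relaxed to $m_1\le(X/m^\flat)^{21/5}X^{-\epsilon}$.

\subsection{Sharpness and the Ramanujan conjecture}
The terms $M^{2\theta_j}Z^{-j}$ reflect actual contributions of the continuous spectrum.

\begin{theorem}\label{lower}
Let $r\ge 4$ and let $X$ be large.
\begin{enumerate}
\item[(a)] Fix a cuspidal representation $\sigma$ for $\PGL_j(\Z)$ with $2\le j\le r-2$. Then $\Delta_X(m,m)\gg_\sigma|\lambda_\sigma(m)|^2X^{-j-\epsilon}$ for all prime powers $m$.
\item[(b)] Fix $1<\alpha<A_{r-1}$. There are primes $p,q\in[X^\alpha,2X^\alpha]$ such that $|\Delta_X(p,q)-\delta_{p=q}|\gg X^{-1-\epsilon}$.
\end{enumerate}
\end{theorem}

Thus for $r\ge10$ the error term $X^{-1+\epsilon}$, which \eqref{main-2} gives for $m\asymp n\le X^{14/5}$, is best possible. One would most like to have orthogonality for all indices up to the size $X^{r-1}$ of the family. Theorem \ref{main} achieves this for $r=3,4$. For general $r$ the problem is essentially the Ramanujan conjecture.

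\begin{theorem}\label{full}
\leavevmode
\begin{enumerate}
\item[(a)] If $\theta_{r-2}=0$ is admissible, then \eqref{main-1} holds with $r-1$ in place of $A_r$, for all $m\le n\le X^{r-1}$.
\item[(b)] Suppose that $\Delta_X(m,m)\ll X^\epsilon$ for all integers $m\le X^A$. Then for $j\le r-2$ the Satake parameters at $p$ of every cuspidal representation for $\PGL_j(\Z)$ are bounded by $p^{j/2A}$.
\end{enumerate}
\end{theorem}

By (b) with $j=3$, replacing $21/5$ by a larger number for a single $r\ge10$ would improve the Kim--Sarnak exponent $5/14$ for $\PGL_3(\Z)$. The range $X^{r-1}$ for infinitely many $r$ would give the Ramanujan conjecture at the finite places for all cusp forms of level one.

\begin{remark}
We do not prove the range $X^{r-1}$ unconditionally for $r\ge5$, and we make no claim of optimality for $5\le r\le 9$. The hypothesis in (a) concerns all levels, while the conclusion in (b) concerns level one. As in \cite[Theorem 1]{J1}, the average is smooth and includes the continuous spectrum.
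\end{remark}

\subsection{Density estimates}
Let $p^{\theta^p(\pi)}$ be the largest modulus of a Satake parameter of $\pi$ at $p$.

\begin{theorem}\label{density}
For a fixed prime $p$ and $\eta\ge0$,
$$|\{\pi\ \mathrm{cuspidal}\mid C(\pi)<X,\ \theta^p(\pi)>\eta\}|\ll_p X^{r-1-2A_r\eta+\epsilon}.$$
\end{theorem}

The saving is at least $6\eta$ for $r\ge4$, and it is $42\eta/5$ for $r\ge10$. In \cite[Theorem 3]{J1} it is $2\eta$, and the saving $4\eta$ obtained in the level aspect in \cite{B} is posed there as a problem. For large $\eta$ the Rankin--Selberg method of Lichtman--Pascadi \cite{LP} is stronger.

\subsection{Short vectors in place of Kloosterman sums}
A Poincar\'e series summed only over the mirabolic subgroup satisfies exact orthogonality. We treat the remaining sum by Cauchy--Schwarz, in the spirit of the geometric approach to the large sieve in \cite{V}. This leads to the expected number of vectors of length about $1/X$ in a random lattice $L_{r-1}$, which comes with a chain of quotients $L_{r-1}\to L_{r-2}\to\cdots$.

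As in non-divergence arguments on the space of lattices (see e.g.\ \cite{EMM}), we follow the sublattice spanned by the short vectors. Either its rank keeps growing along the chain, and then it has few short vectors, or it becomes separated from the rest of the lattice by a gap. A gap at rank $j$ lets us pass to a constant term, which we expand over the spectrum of $\GL(j)$. The root exchange technique of \cite{JPSS2, GRS} then saves one power of the $\GL(j)$ conductor for every remaining link in the chain. This makes the spectral integral converge.

\section{Preliminary set-up}

\subsection{Basic notations}\label{notation}
Implied constants may depend on $r$ and $\epsilon$. Let $N_i\subset P_i\subset\GL_i$ be the upper triangular unipotent subgroup and the mirabolic subgroup. Matrices act on row vectors, with standard basis $e_1,e_2,\dots$, and $\GL_i$ is embedded in larger groups as the upper left block. We write $\delta$ for the modular character of the Borel subgroup. Let $\psi$ be the standard character of $\A/\Q$, with $\psi_\infty(x)=e(x)=e^{2\pi ix}$, and put $\psi(u):=\psi(\sum u_{a,a+1})$ on $N_i$. The groups $\GL_i(\Z_p)$, $\Z_p$ and $\A/\Q$ have volume one.

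Suppose that $\phi$ is left $P_{i-1}(\Q)$-invariant and transforms by $\psi$ under the $i$-th column of the unipotent group. For $\gamma\in P_{i-1}(\Q)\backslash\GL_{i-1}(\Q)$, the functions $\phi(\gamma\,\cdot)$ transform under this column by the distinct characters $x\mapsto\psi(e_{i-1}\gamma x)$. Hence the cross terms in $|\sum_\gamma\phi(\gamma\,\cdot)|^2$ integrate to zero against any weight invariant under the column. We refer to this step of the Rankin--Selberg unfolding as \emph{Parseval}.

The \emph{Kirillov norm} of a Whittaker function on $\GL_j$ is its $L^2$-norm on $N_{j-1}\backslash\GL_{j-1}$. On an irreducible generic unitary representation it is $\GL_j$-invariant \cite{Be, Ba}.

\subsection{The weight}\label{weight}
Write $g\in G$ as $g=\begin{pmatrix}h&x\\&1\end{pmatrix}\begin{pmatrix}I&\\c&1\end{pmatrix}$, so that $dg=|\det h|^{-1}dx\,dh\,dc$. Let $f_X(g):=X^{r-1}f_\circ(h,x,Xc)$, where $f_\circ\ge0$ is a fixed smooth function of mass one supported sufficiently close to $(I,0,0)$. Put $\phi_X(g):=\int_{N_r(\R)}f_X(ug)\overline{\psi(u)}du$. The weight of \cite{J1} is
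\begin{equation}\label{defn-J}
J_X(\pi):=\sum_W|\pi(f_X)W(1)|^2=\sup_{\|W\|=1}\Big|\int_{N_r(\R)\backslash G}W\overline{\phi_X}\Big|^2,
\end{equation}
where the sum is over an orthonormal basis of the Whittaker model for the Kirillov norm. Unfolding the Poincar\'e series
$$\cP_m(g):=\delta^{-1/2}(\tilde m)\sum_{\gamma\in N_r(\Z)\backslash\Gamma}\phi_X(\tilde m\gamma g)$$
gives the spectral side of the Kuznetsov formula \cite[\S2]{J1}: the inner product $\langle\cP_m,\cP_n\rangle$ is the numerator of $\Delta_X(m,n)$. By \cite[Theorem 1]{J1} and its proof, the denominator is $\|\phi_X\|^2\asymp X^{r-1}$. This also holds for $r=2$.

\subsection{Conductors}\label{conductors}
Let $K_0(T,\tau)$ be the set of $g\in\GL_j(\R)$ within $\tau$ of the identity with $|g_{jb}|<\tau/T$ for $b<j$. We use the following form of \cite[Theorem 7]{JN}. Let $\sigma$ be the archimedean component of an isobaric sum of unitary cuspidal representations, with central character $\omega$. There is a unit Whittaker function $W$ with $W(1)\gg1$ such that $W(g)-\omega(g_{jj})W(1)\to0$ as $\tau\to0$, uniformly in $\sigma$ and $g\in K_0(C(\sigma),\tau)$. In particular
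\begin{equation}\label{J-large}
J_X(\pi)\gg1\quad\text{for all }\pi\in\hat\X_\gen\text{ with }C(\pi)\le X.
\end{equation}

In the other direction we use the Capelli determinant $D_w$, the column determinant of $\big(E_{ab}+(w+\frac{j+1}2-b)\delta_{ab}\big)_{a,b\le j}$; see \cite{HU}. It is central in the enveloping algebra. It acts on $\sigma$ by $\prod_a(w+\nu_a)$, where $\nu$ is the infinitesimal character, and $\prod_a(1+|\nu_a|)\asymp C(\sigma)$. By the pigeonhole principle, for bounded $\beta$ there is $w\in\{0,2,\dots,2j\}$ such that
\begin{equation}\label{capelli}
D_w\text{ acts on }\sigma\otimes|\det|^\beta\text{ by a scalar of size}\gg C(\sigma).
\end{equation}
Each monomial of $D_w$ has at most one factor $E_{ab}$ from each row and from each column.

At a prime $p$, let $K_1(p^l)\subset\GL_j(\Z_p)$ be the subgroup with last row $\equiv e_j \bmod p^l$. We write $x_+:=\max(x,0)$.

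\begin{lemma}\label{oldforms}
Let $j\ge2$. Let $\sigma$ be an irreducible generic unitary representation of $\GL_j(\Q_p)$ of conductor $p^{\mathfrak c}$, whose $L$-factor has parameters $|\alpha_b|\le p^\theta$ with $\theta<1/2$. Let $W$ be fixed by $K_1(p^{\mathfrak c+l})$, and let $\lambda$ be a partition with at most $j-1$ parts. Then the cell $N_{j-1}p^\lambda\GL_{j-1}(\Z_p)$ carries a proportion
$$\ll(1+\lambda_1)^{2j}p^{(2\theta-1)(\lambda_1-l)_+}$$
of the squared Kirillov norm of $W$.
\end{lemma}

\begin{proof}
Put $w_\mu:=\delta^{-1/2}(p^\mu)W(p^\mu)$, with $\delta$ taken on $\GL_{j-1}$, and normalize so that $\sum|w_\mu|^2=1$. Let $\beta_b:=\alpha_bp^{-1/2}$. The theory of newvectors \cite{JPSS1} and Reeder's basis of oldvectors \cite{R} give
$$\sum_\mu w_\mu s_\mu(x_1,\dots,x_{j-1})=\mathcal Q(x)\prod_{a,b}(1-\beta_bx_a)^{-1}.$$
Here $s_\mu$ is the Schur polynomial and $\mathcal Q$ is a polynomial of degree at most $l$ in each variable.

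Multiply by $\prod_{a<a'}(1-x_{a'}/x_a)$. By the Weyl character formula, every coefficient on the left is now $0$ or some $\pm w_\mu$, and that of $x^\lambda$ is $w_\lambda$. Extract the coefficient of $x_2^{\lambda_2}\cdots x_{j-1}^{\lambda_{j-1}}$. We obtain a series $\sum u_\nu x_1^\nu$ with $|u_\nu|\le1$ and $u_{\lambda_1}=w_\lambda$, whose product with $\prod_b(1-\beta_bx_1)$ has no terms of degree $>l$. Solving this recurrence gives $u_\nu\ll\nu^jp^{(\theta-1/2)(\nu-l)}$ for $\nu>l$.
\end{proof}

\subsection{Lattices}
For a Euclidean lattice $L$, let $\cN(L,t)$ be the number of its nonzero vectors of length at most $t$, and let $V(L,t)$ be the intersection of $L$ with their real span. We call $L$ \emph{$t$-spanned} if $V(L,t)=L$. The following facts are standard (see \cite{C}; the last one is Poisson summation).
\begin{enumerate}
\item[(L1)] If $V$ is $t$-spanned of rank $j\ge1$, then $\cN(V,t')\asymp t'^j/\covol V$ for $t'\ge t$, and every point of $V\otimes\R$ is within $jt$ of $V$.
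\item[(L2)] Given a full flag of primitive sublattices of $L$, the covolume of any sublattice of rank $j$ is at least the product of the $j$ smallest covolumes of the successive quotients.
\item[(L3)] If $\cN(L,t)=0$, then the dual lattice $L^*$ is $O(1/t)$-spanned.
\item[(L4)] If $L$ has rank $k$, then $\cN(L,t)\ll t^k(\covol L)^{-1}(1+\cN(L^*,1/t))$.
\end{enumerate}
To $g\in\GL_k(\A)$ we attach the lattice $L(g):=\{xg_\infty\mid x\in\Q^k,\ xg_{\mathrm{fin}}\in\hat\Z^k\}$.

\subsection{The Kuznetsov measure on $\GL(j)$}
Let $\sigma=\otimes\sigma_v$ be an isobaric sum of unitary cuspidal representations, of total degree $j$ and any level. We give $\sigma_\infty$ the Kirillov norm. We give $\sigma_p$ the multiple of the Kirillov norm for which the newvector with $W(1)=1$ has norm one. The squared Kirillov norm of that newvector is $\sum_\mu|s_\mu(\alpha)|^2p^{-|\mu|}$, which lies between $1$ and $(1-p^{2\theta_j-1})^{-j^2}$. So the two norms are comparable, uniformly in $p$.

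For $\phi_v\in C_c^\infty(N_j\backslash\GL_j(\Q_v),\psi)$ define $\phi_v[\sigma_v]\in\sigma_v$ by $\langle\phi_v[\sigma_v],W\rangle=\int\phi_v\overline W$. By the spectral decomposition and the uniqueness of Whittaker models, there is a positive measure $\nu_j$ on the set of these $\sigma$ such that
\begin{equation}\label{kuznetsov}
\int_{\GL_j(\Q)\backslash\GL_j(\A)}\Big|\sum_{\gamma\in N_j(\Q)\backslash\GL_j(\Q)}\phi(\gamma h)\Big|^2dh=\int\prod_v\|\phi_v[\sigma_v]\|^2d\nu_j(\sigma)
\end{equation}
for all factorizable $\phi\in C_c^\infty(N_j(\A)\backslash\GL_j(\A),\psi)$. Put $C(\sigma):=\prod_vC(\sigma_v)$.

\begin{lemma}\label{convergence}
The integral $\int C(\sigma)^{-w}d\nu_j(\sigma)$ converges for $w>j+1$.
\end{lemma}

\begin{proof}
It suffices to show that the $\sigma$ of finite conductor $q$ with $C(\sigma_\infty)\le T$ have measure $O((qT)^j)$. Let $\phi_{\mathrm{fin}}$ be supported on $N_jK_1(q)$, with value $\mathrm{vol}(K_1(q))^{-1}$ on $K_1(q)$. Let $\phi_\infty$ be the $\psi$-average of a non-negative bump of mass one on $\{g\in K_0(T,\tau)\mid|g_{jj}-1|<\tau/T\}$. Then $\|\phi\|^2\ll(qT)^j$. Pairing with newvectors shows that the product in \eqref{kuznetsov} is $\gg1$ for the $\sigma$ in question.

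If $\phi(h)\phi(\gamma h)\ne0$, then $e_j\gamma$ gives a vector of length $O(1)$ in $L(h)$. By (L2) all nonzero vectors of $L(h)$ have length $\gg1$. Hence at each point only $O(1)$ cosets of $P_j(\Q)$ contribute to the left side of \eqref{kuznetsov}. By Cauchy--Schwarz and Parseval that side is $\ll\|\phi\|^2$.
\end{proof}

\section{Reduction to a lattice point problem}

From now on $k:=r-1$. Given $m$, let $d:=\diag(d_1,\dots,d_k)$ as in \eqref{tuples}, and let $M:=m_1=d_1/d_2$. A \emph{test function} is a function $f=\otimes f_v\in C_c^\infty(N_k(\A)\backslash\GL_k(\A),\psi)$ of the following kind. The component $f_p$ is right $\GL_k(\Z_p)$-invariant, supported on $N_k\,d\,\GL_k(\Z_p)$, positive at $d$, and of $L^2$-norm one. The component $f_\infty$ lies in a fixed bounded subset of $C_c^\infty(N_k\backslash\GL_k(\R),\psi)$, on which implied constants may depend. Right derivatives $Df$ of bounded order are again test functions.

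For $1\le i\le k$ put $Q_i:=\GL_{i-1}N_k$ and
$$F_i(g):=\sum_{\gamma\in N_{i-1}(\Q)\backslash\GL_{i-1}(\Q)}f(\gamma g),\qquad d\mu_i:=|F_i(g)|^2dg\ \text{ on }Q_i(\Q)\backslash\GL_k(\A).$$
Let $L_i(g)$ be the quotient of $L(g)$ by the sublattice corresponding to $\langle e_{i+1},\dots,e_k\rangle$, with the quotient metric. Let $\xi_i$ generate the kernel of $L_i\to L_{i-1}$. The pair $(L_i,\Z\xi_i)$ is well defined on $Q_i(\Q)\backslash\GL_k(\A)$.

\begin{lemma}\label{chain}
The isometry class of $L_{i-1}$ has the same distribution under $\mu_i$ as under $\mu_{i-1}$. Each $\mu_i$ has mass $\|f\|^2\ll1$. On the support of $\mu_i$ we have $|\xi_i|\asymp1/d_i$ and $\covol L_i\asymp(d_1\cdots d_i)^{-1}$, and every sublattice of $L_i$ of rank $j$ has covolume $\gg(d_1\cdots d_j)^{-1}$. If $V=V(L_i,t)$ has rank $j\ge1$, then
\begin{equation}\label{trivial}
\cN(L_i,t)\asymp t^j/\covol V\ll M(d_2t)^j.
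\end{equation}
\end{lemma}

\begin{proof}
We have $F_i=\sum_{P_{i-1}(\Q)\backslash\GL_{i-1}(\Q)}F_{i-1}(\gamma\,\cdot)$, and the isometry class of $L_{i-1}$ is invariant under the $i$-th column. So the first two claims follow from Parseval. If $F_i(g)\ne0$, then $f(\gamma g)\ne0$ for some $\gamma\in\GL_{i-1}(\Q)$. Hence $L_i$ has a flag starting with $\Z\xi_i$ whose successive quotients have covolumes $\asymp1/d_i,\dots,1/d_1$. Now apply (L1), (L2) and $d_1\cdots d_j\le Md_2^j$.
\end{proof}

Define
$$\cA_m(Z):=\sup_f\int\cN\Big(L_k,\frac1{d_2Z}\Big)d\mu_k,$$
where the supremum is over test functions.

\begin{prop}\label{reduction}
For a suitable bounded set of $f_\infty$ and a constant $c_0>0$,
$$|\Delta_X(m,n)-\delta_{m=n}|^2\ll(\rho+\rho^{-1})\,\cA_m\Big(\frac{c_0X}{\rho m^\flat}\Big)\cA_n\Big(\frac{c_0\rho X}{n^\flat}\Big).$$
\end{prop}

\begin{proof}
Let $\Gamma_P:=P_r(\Z)\subset\Gamma$, and let $\cF_m$ be the part of $\cP_m$ with $\gamma\in N_r(\Z)\backslash\Gamma_P$. Then $\cP_m=\sum_{\Gamma_P\backslash\Gamma}\cF_m(\gamma\,\cdot)$. Equal cosets contribute $\int_{\Gamma_P\backslash G}\cF_m\overline{\cF_n}$ to $\langle\cP_m,\cP_n\rangle$. By Parseval, applied column by column, this is $\delta_{m=n}\|\phi_X\|^2$. By Cauchy--Schwarz, distinct cosets contribute at most $(\Sigma(m,n)\Sigma(n,m))^{1/2}$, where
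$$\Sigma(m,n):=\int_{\Gamma_P\backslash G}|\cF_m(g)|^2\,\big|\{1\ne\gamma\in\Gamma_P\backslash\Gamma\mid\cF_n(\gamma g)\ne0\}\big|\,dg.$$

Use the coordinates of \S\ref{weight}. If $\cF_m(g)\neq0$, then $|c|\ll1/X$ and $|\det h|\asymp1/\det\tilde m$. A coset $\gamma\ne1$ is determined by its last row $(a,b)$, where $0\ne a\in\Z^k$. If $\cF_n(\gamma g)\ne0$, the last row of $\gamma g$ is $t(c',1)$ with $|c'|\ll1/X$, and comparing determinants gives $|t|\asymp\rho$. Since $(ah,ax+b)=t(c'-c,1)$, we get $|ah|\ll\rho/X$ and $|ax+b|\ll\rho$. So the number of cosets is $\ll(1+\rho)\cN(\Z^kh,\rho/c_0X)$.

This bound does not depend on $x$. Parseval in $x$ and integration over $c$ therefore bound $\Sigma(m,n)$ by $O((1+\rho)X^{r-1})$ times the supremum over $c$ of
$$\int_{P_k(\Z)\backslash\GL_k(\R)}\Big|\delta^{-1/2}(d)\sum_{\gamma\in N_k(\Z)\backslash P_k(\Z)}f_\infty(d\gamma h)\Big|^2\cN\Big(\Z^kh,\frac\rho{c_0X}\Big)dh.$$
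Here $f_\infty(h):=X^{1-r}|\det h|^{-1/2}\phi_X(h,0,c)$, which lies in a bounded set. The expression inside the absolute value is $F_k(g)$ at $g_\infty=d_kh$, $g_{\mathrm{fin}}=d_k$, where $L(g)=\Z^kh$. These points form the only component of $P_k(\Q)\backslash\GL_k(\A)/\GL_k(\hat\Z)$ on which $F_k$ can be nonzero. Hence the integral is at most $\cA_m(c_0X/\rho m^\flat)$. The same argument applies to $\Sigma(n,m)$, with $1/\rho$ in place of $\rho$.
\end{proof}

By Lemma \ref{chain}, $\cA_m(Z)=0$ when $Z/M$ is large. So Proposition \ref{reduction} contains the exact identity of \cite{J1}.

\begin{remark}\label{level}
The group $\Gamma_0(q)$ contains $\Gamma_P$, and its last rows have $a\in q\Z^k$. Thus Proposition \ref{reduction} holds for $\langle\cP_m,\cP_n\rangle/\|\phi_X\|^2$ on $\Gamma_0(q)$, with $qX$ in place of $X$. The quantity $\cA_m$ does not involve the level. So Theorems \ref{main}, \ref{general} and \ref{full}(a) hold there with $qX$ in place of $X$.
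\end{remark}

\section{The mean square of a constant term}

Fix $1\le j<i\le k$ and let $H:=\GL_j$. Let $Y_i$ be the abelian unipotent group with entries $(a,b)$, $b\le j<a<i$, and put
$$F_i^\circ(g):=\int_{Y_i(\Q)\backslash Y_i(\A)}F_i(yg)dy.$$
Let $V_j(g)\subset L_i(g)$ be the primitive sublattice corresponding to $\langle e_1,\dots,e_j\rangle$, and let $S\subset Q_i$ be the stabilizer of this subspace modulo $\langle e_{i+1},\dots,e_k\rangle$. The cosets $S(\Q)\backslash Q_i(\Q)$ parametrize the primitive sublattices of $L_i$ of rank $j$ that do not contain $\xi_i$. The covolume of $V_j(g)$ is the product over all places of
$$\cV_i(g):=\frac{\|(e_1\wedge\dots\wedge e_j\wedge e_{i+1}\wedge\dots\wedge e_k)g\|}{\|(e_{i+1}\wedge\dots\wedge e_k)g\|},$$
with the Euclidean norm at $\infty$ and the maximum norm at $p$. We use the same symbol for the product, and we also use this definition for $i=j$.

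\begin{prop}\label{constant-term}
If $s>1$ and $s(i-j)>j+1$, then
$$\cI:=\int_{S(\Q)\backslash\GL_k(\A)}|F_i^\circ|^2\,\cV_i^{-s}dg\ll_s d_1^\epsilon(d_1\cdots d_j)^sM^{2\theta_j-1}.$$
\end{prop}

\subsection{Unfolding}
Let $U_i$ be the unipotent group generated by $Y_i$, the entries $(a,b)$ with $j<a<b$, and the entries $(a,b)$ with $a\le j$, $b>i$. It is the unipotent radical of a parabolic subgroup whose Levi has one block $\GL_{j+1}$, on the indices $\{1,\dots,j,i\}$, and otherwise blocks of size one. Put $\psi'(u):=\psi(\sum_{a>j}u_{a,a+1})$. The group $H$ normalizes $U_i$, with modular character $\delta_i(h)=|\det h|^{k+j+1-2i}$, and it fixes $\psi'$.

Let $z(y)$ be the unipotent matrix with the column vector $y$ in the entries $(1,i),\dots,(j,i)$. For $i\ge j+2$ let $x(\eta)$ have the row vector $\eta$ in the entries $(i-1,1),\dots,(i-1,j)$. Then $U_i$ and $U_{i-1}$ are obtained from $U_i\cap U_{i-1}$ by adjoining the $x(\eta)$ and the $z(y)$, respectively. Both families normalize $U_i\cap U_{i-1}$ and fix $\psi'$ on it. Their commutator has the single entry $\eta y$ at $(i-1,i)$.

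Locally and globally, define $f^{(i)}(g):=\int_{Y_i}f(yg)dy$. Then $f^{(j+1)}=f$ and $f^{(i)}(g)=\int f^{(i-1)}(x(\eta)g)d\eta$. By induction, $f^{(i)}$ transforms under $U_i$ by $\psi'$. It also transforms under $N_j$ by $\psi$. For fixed $g$, the function $(h,y)\mapsto f(hyg)$ on $N_j\backslash H\times Y_i$ has compact support, since the wedge of the last $k-j$ rows bounds $y$.

At a place $v$ define the $\sigma_v$-valued function
$$\ff_i(g):=\big(h\mapsto f_v^{(i)}(hg)\,\delta_i(h)^{-1/2}|\det h|^{-s/2}\big)[\sigma_v].$$
For $u\in U_i$ and $h\in H$ it satisfies
\begin{equation}\label{equivariance}
\ff_i(uhg)=\psi'(u)\,\delta_i(h)^{1/2}|\det h|^{s/2}\sigma_v(h)\ff_i(g).
\end{equation}
Both $\cV_i$ and $\cV_{i-1}$ are $U_i$-invariant and transform under $H$ by $|\det h|$. So we may integrate the following densities over $(HU_i\backslash\GL_k)(\Q_v)$:
$$\cI_{i,v}:=\int\|\ff_i\|^2\cV_i^{-s},\qquad\cI'_{i,v}:=\int\|\ff_i\|^2\cV_{i-1}^{-s}.$$

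\begin{lemma}\label{unfolding}
We have $\cI=\int\prod_v\cI_{i,v}\,d\nu_j(\sigma)$.
\end{lemma}

\begin{proof}
Let $H'$ be the general linear group on the indices $j+1,\dots,i-1$. Then $HH'Y_i$ is a lower parabolic subgroup of $\GL_{i-1}$. Decompose the sum defining $F_i$ into the cells $N_{i-1}wHH'Y_i$. If $wY_iw^{-1}$ contains a simple root group, the cell contributes zero to $F_i^\circ$, because $\psi$ is non-trivial on that group. This happens unless $w$ places the indices $1,\dots,j$ before all the others, that is, unless the cell is open. Therefore
$$F_i^\circ(g)=\sum_{\gamma'\in(N_k\cap H')(\Q)\backslash H'(\Q)}\ \sum_{\gamma\in N_j(\Q)\backslash H(\Q)}f^{(i)}(\gamma\gamma'g).$$
We have $S=HH'U_i$, and $\cV_i$ is invariant under $H'(\A)U_i(\A)$. Parseval in the columns $i,i-1,\dots,j+2$, restricted to the rows $a>j$, removes the sum over $\gamma'$. This gives
$$\cI=\int_{H(\Q)U_i(\A)\backslash\GL_k(\A)}\Big|\sum_{\gamma\in N_j(\Q)\backslash H(\Q)}f^{(i)}(\gamma g)\Big|^2\cV_i(g)^{-s}dg.$$
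Integrate first over $H(\Q)\backslash H(\A)$ and apply \eqref{kuznetsov}. The integrand is then non-negative and factorizable, so the claim follows by Tonelli's theorem.
\end{proof}

\subsection{Local computations}
Put $\cC_i:=\cV_i/\cV_{i-1}$. By the Iwasawa decomposition, each coset in $HU_i\backslash\GL_k$ has a representative $z(y)a\kappa$. Here $a$ is diagonal and scalar on the block $\{1,\dots,j,i\}$, and $\kappa$ is in the maximal compact subgroup. Directly from the definition,
$$\cC_i(z(y)a\kappa)=\|(1,y)\|.$$

\begin{lemma}\label{descent}
\leavevmode
\begin{enumerate}
\item[(a)] For $i\ge j+2$ we have $\cI'_{i,v}=\cI_{i-1,v}$.
\item[(b)] For $i\ge j+1$ we have $\cI_{i,p}\le C(\sigma_p)^{-s}\cI'_{i,p}$.
\item[(c)] For $i\ge j+1$ we have $\cI_{i,\infty}(f)\ll C(\sigma_\infty)^{-s}\sum_D\cI'_{i,\infty}(Df)$, where $D$ runs over a fixed finite set of right derivatives.
\end{enumerate}
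\end{lemma}

\begin{proof}
(a) Since $x(\eta)h=hx(\eta h)$ and $\delta_{i-1}=\delta_i|\det|^2$, we have $\ff_i(g)=\int\ff_{i-1}(x(\eta)g)d\eta$. By the commutator relation,
$$\ff_i(z(y)g)=\int\psi(\eta y)\,\ff_{i-1}(x(\eta)g)d\eta.$$
Plancherel's theorem gives $\int\|\ff_i(z(y)g)\|^2dy=\int\|\ff_{i-1}(x(\eta)g)\|^2d\eta$. The function $\cV_{i-1}$ is invariant under the group $U_{i-1}U_i$. Multiply by $\cV_{i-1}^{-s}$ and integrate over $HU_{i-1}U_i\backslash\GL_k$.

(b) Using the maximal compact subgroup of $H$, we may take $g=z(y)a\kappa$ with $y_1=\dots=y_{j-1}=0$. Let $h\in\GL_j(\Z_p)$ have last column congruent to that of the identity modulo $\cC_i(g)$. Then $g^{-1}hg\in\GL_k(\Z_p)$, so $h$ fixes $\ff_i(g)$ by \eqref{equivariance}. These $h$ form the transpose of $K_1(\cC_i(g))$, and $\sigma_p$ has the same conductor as its contragredient. By \cite{JPSS1}, $\ff_i(g)=0$ unless $\cC_i(g)\ge C(\sigma_p)$.

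(c) Take $g$ as in (b). For $b,b'\le j$ we have $z(y)^{-1}E_{bb'}z(y)=E_{bb'}+y_{b'}E_{bi}$, and this commutes with $a$. Hence $g^{-1}E_{bb'}g$ is $O(1)$ for $b'<j$ and $O(\cC_i(g))$ for $b'=j$. So $\mathrm{Ad}(g^{-1})D_w$ has coefficients $O(\cC_i(g))$. Apply $D_w^B$ to \eqref{equivariance} in the variable $h$, and use \eqref{capelli}. For every integer $B\ge0$ we get
$$\|\ff_i(g)\|\ll_B\big(\cC_i(g)/C(\sigma_\infty)\big)^B\sum_{\deg D\le jB}\|D\ff_i(g)\|.$$
Take $B=0$ if $\cC_i(g)\ge C(\sigma_\infty)$, and $B\ge s/2$ otherwise.
\end{proof}

\begin{lemma}\label{base}
We have $\cI'_{j+1,\infty}\ll1$ and
$$\cI_{j+1,p}\ll(1+\ord_pd_1)^{2j+1}\,|d_1\cdots d_j|_p^{-s}\,|M|_p^{1-2\theta_j}\,C(\sigma_p)^{-s}.$$
If $p\nmid d_1$ and $\sigma_p$ is unramified, then $\cI_{j+1,p}=1+O(p^{-s})$.
\end{lemma}

\begin{proof}
Fix $a$ and $\kappa$, and put $\phi(h):=f_v(ha\kappa)|\det h|^{-(k-j-1+s)/2}$. Then
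$$\langle\ff_{j+1}(z(y)a\kappa),W\rangle=\int_{N_j\backslash H}\psi(e_jhy)\phi(h)\overline{W(h)}dh.$$
Fibre this integral over the last row $\eta=e_jh$. We find that $y\mapsto\ff_{j+1}(z(y)a\kappa)$ is the Fourier transform of a function $\uu(\eta)$. Up to a constant $\asymp1$, it is given by
\begin{equation}\label{defn-u}
\langle\uu(e_jh),W\rangle=\int_{N_{j-1}\backslash\GL_{j-1}}\big(\phi\overline W|\det|^{-1}\big)(h'h)dh'.
\end{equation}
Plancherel, Cauchy--Schwarz in \eqref{defn-u}, and the invariance of the Kirillov norm give
$$\int\|\ff_{j+1}(z(y)a\kappa)\|^2dy=\int\|\uu(\eta)\|^2d\eta\ll\int_{N_j\backslash H}|\phi|^2|\det|^{-1}.$$
Integrating over $a$ and $\kappa$, we obtain
\begin{equation}\label{total-mass}
\cI'_{j+1,v}\ll\int_{N_k\backslash\GL_k(\Q_v)}|f_v|^2\cV_j^{-s}.
\end{equation}
The right side is $O(1)$ at $\infty$ and equals $|d_1\cdots d_j|_p^{-s}$ at $p$. If $p\nmid d_1$ and $\sigma_p$ is unramified, the region $y\in\Z_p^j$ contributes exactly $1$ to $\cI_{j+1,p}$, and $\cC_{j+1}\ge p$ elsewhere. This proves the first and last claims.

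Now let $C(\sigma_p)=p^{\mathfrak c}$ and $l\ge0$. We claim that restricting to $\cC_{j+1}\le p^{\mathfrak c+l}$ improves \eqref{total-mass} by the factor
\begin{equation}\label{gain}
O\big((1+\ord_pd_1)^{2j}p^{(2\theta_j-1)(\ord_pM-l)_+}\big).
\end{equation}
The function $\phi$ is supported on $N_j\diag(d_1,\dots,d_j)d_{j+1}^{-1}\GL_j(\Z_p)$. So $\uu$ is supported on $p^be_j\GL_j(\Z_p)$, where $b:=\ord_p(d_j/d_{j+1})$. Also $\uu(\eta\kappa')=\sigma_p(\kappa')^{-1}\uu(\eta)$ for $\kappa'\in\GL_j(\Z_p)$. Restricting to $\|y\|\le p^\nu$ amounts to averaging $\uu$ over the cosets of $p^\nu\Z_p^j$.

If $j=1$, then $b=\ord_pM$. For ramified $\sigma_p$ the average vanishes unless $\nu\ge b+\mathfrak c$. For unramified $\sigma_p$ and $\nu\le b$, averaging multiplies the squared $L^2$-norm by at most $p^{\nu-b}$. Taking $\nu=\mathfrak c+l$ gives \eqref{gain}.

If $j\ge2$, we enlarge the region by taking $\nu=\mathfrak c+l+b$. Averaging then replaces $\uu(p^be_j)$ by its projection to the $K_1(p^{\mathfrak c+l})$-fixed vectors. (If $\mathfrak c+l=0$ it also spreads the function over $p^b\Z_p^j$, which only lowers the norm.) Thus in \eqref{defn-u} we need only consider $W$ fixed by $K_1(p^{\mathfrak c+l})$. For $h=p^b$ the integrand is supported on a single cell, with $\lambda_1=\ord_p(d_1/d_j)\ge\ord_pM$. Inserting Lemma \ref{oldforms} in the Cauchy--Schwarz step gives \eqref{gain}.

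Finally, $\cC_{j+1}\ge p^{\mathfrak c}$ on the support of $\ff_{j+1}$, as shown in the proof of Lemma \ref{descent}(b). Multiply \eqref{gain} by $p^{-(\mathfrak c+l)s}$ and sum over $l\ge0$. Since $s>1\ge1-2\theta_j$, this proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constant-term}]
Apply Lemma \ref{descent} repeatedly at each place, and then Lemma \ref{base}. Since $s>1$, this gives
$$\prod_v\cI_{i,v}\ll(d_1C(\sigma))^\epsilon(d_1\cdots d_j)^sM^{2\theta_j-1}C(\sigma)^{-s(i-j)}.$$
The proposition follows from Lemmas \ref{unfolding} and \ref{convergence}.
\end{proof}

\section{Counting short vectors}

\subsection{The general bound}
Let $R\ge d_1^\epsilon$ and $0<t\le1$. We say that $(L_i,\xi_i)$ has a \emph{gap at $(j,t)$} if the following three conditions hold:
\begin{itemize}
\item $V:=V(L_i,t)$ has rank $j$;
\item $\xi_i\notin V$;
\item the projection $L'$ of $L_i$ orthogonally to $V+\Z\xi_i$ has $\cN(L',Rt/2)=0$.
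\end{itemize}

\begin{lemma}\label{gap}
With $i,j,s$ as in Proposition \ref{constant-term},
$$\int_{\text{gap at }(j,t)}(\covol V)^{-s}d\mu_i\ll d_1^\epsilon(d_1\cdots d_j)^sM^{2\theta_j-1}.$$
\end{lemma}

\begin{proof}
Let $\Omega\subset S(\Q)\backslash\GL_k(\A)$ be the set on which $V_j(g)$ is $t$-spanned and $\cN(L',Rt/2)=0$, with $L'$ now formed from $V_j(g)$. The left side is at most $\int_\Omega|F_i|^2\cV_i^{-s}$. Both $\Omega$ and $\cV_i$ are invariant under $Y_i(\A)$.

Fix $g\in\Omega$. The group $Y_i$ normalizes the part of $N_k$ in the columns beyond $i$, and fixes $\psi$ on it. So in studying $y\mapsto F_i(yg)$ we may assume that $g=\diag(h,a)\kappa$, with $h\in\GL_i(\A)$, $a$ diagonal and $\kappa$ in the maximal compact subgroup. By right $\GL_k(\hat\Z)$-invariance, this function lives on the torus
$$(\mathrm{Hom}(L',V_j)\otimes\R)/\mathrm{Hom}(L',V_j).$$
Its derivatives in unit directions are right derivatives of $F_i$ with bounded coefficients. By (L3), the lattice $\mathrm{Hom}(L',V_j)=L'^*\otimes V_j$ is $O(1/R)$-spanned. So every nonzero frequency of the torus has size $\gg R$. Hence, for every $B$,
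$$\int_\Omega|F_i-F_i^\circ|^2\cV_i^{-s}\ll_BR^{-2B}\sum_{\deg D\le B}\int_\Omega|DF_i|^2\cV_i^{-s}.$$

Apply Lemma \ref{chain} to the test function $Df$. On the support of $DF_i$ the lattice $L_i$ has $\ll d_1^{O(1)}$ primitive $t$-spanned sublattices, each of covolume $\gg d_1^{-k}$. The right side is therefore $\ll R^{-2B}d_1^{O(1)}$, which is $O(1)$ for large $B$. Proposition \ref{constant-term} bounds the contribution of $F_i^\circ$.
\end{proof}

\begin{prop}\label{short}
For $Z\gg1$ we have $\cA_m(Z)\ll(d_1Z)^\epsilon E(M,Z)$.
\end{prop}

\begin{proof}
Let $R$ be a large constant times $(d_1Z)^\epsilon$. If $Z\le R^k$, then \eqref{trivial} gives $\cA_m(Z)\ll M$, which suffices. Otherwise put $t_i:=R^{k-i}/(d_2Z)$, so that $2t_i<|\xi_i|$ for $i\ge2$.

By Lemma \ref{chain} and disintegration, the $\mu_i$ are the marginals of one measure on sequences $(g_k,\dots,g_1)$ for which $L_{i-1}(g_i)$ is isometric to $L_{i-1}(g_{i-1})$. Fix such a sequence. Write $\cN_i:=\cN(L_i,t_i)$, and suppose that $\cN_k\ge1$.

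We descend from $i=k$ with a counter $a$, initially $0$. Let $j$ be the rank of $V=V(L_i,t_i)$. We maintain the conditions
\begin{equation}\label{invariant}
j\ge1,\qquad i+j+2a\ge r,\qquad\cN_k\ll R^{O(1)}Z^{-a}\cN_i.
\end{equation}
They hold at the start. If $j+a>j_0$ we stop, and \eqref{trivial} gives $\cN_k\ll R^{O(1)}MZ^{-j_0-1}$. This is the last term of $E$. Otherwise $i-j\ge r-2(j+a)\ge1$, and there are three cases.

\emph{Case 1: $\xi_i\in V$.} Then $j\ge2$, since $|\xi_i|>t_i$. The image of $V$ in $L_{i-1}$ is $t_i$-spanned, of rank $j-1$ and covolume $\asymp d_i\covol V$. By (L1), $\cN_i\ll d_2t_i\cN_{i-1}\le R^kZ^{-1}\cN_{i-1}$. We pass to level $i-1$ and increase $a$ by one. This preserves \eqref{invariant}.

\emph{Case 2: $\xi_i\notin V$, but there is no gap at $(j,t_i)$.} The image of $V$ in $L_{i-1}$ is $t_i$-spanned of rank $j$. By (L1), a nonzero vector of $L'$ of length at most $Rt_i/2$ lifts to a vector of $L_{i-1}$ of length at most $Rt_i/2+jt_i\le t_{i-1}$. So the rank at level $i-1$ is at least $j+1$. Moreover $\cN_i\le\cN_{i-1}$, since the projection is injective on vectors of length at most $t_i$. We pass to level $i-1$, and \eqref{invariant} is preserved.

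\emph{Case 3: there is a gap at $(j,t_i)$.} We stop, and put $s:=s_{j+a}+\epsilon$. Then $s>1$ and $s(i-j)>j+a+1$. Since $\cN_k\ge1$,
$$\cN_k\le\cN_k^s\ll R^{O(1)}\big(Z^{j+a}d_2^j\covol V\big)^{-s}.$$
By Lemma \ref{gap}, the sequences that stop here with given $(i,j,a)$ contribute
$$\ll R^{O(1)}M^{2\theta_j-1}(M/Z^{j+a})^{s}$$
to the integral of $\cN_k$. As $\theta_j\le\theta_{j+a}$, this is at most $R^{O(1)}$ times the $(j+a)$-th term of $E$.

Every sequence stops, and there are $O(1)$ triples $(i,j,a)$.
\end{proof}

\subsection{Two further bounds}
In this subsection $m=M$ is an integer, so $d_2=1$.

\begin{prop}\label{weil}
If $r\ge4$ and $Z\gg1$, then $\cA_M(Z)\ll(MZ)^\epsilon(MZ^{-3}+M^{1/2}Z^{-3/2})$.
\end{prop}

\begin{proof}
We may assume that $Z$ is large. Short vectors then inject into $L_3$, so it suffices to bound $\int\cN(L_3,1/Z)d\mu_3$. In Iwasawa coordinates for the parabolic of type $(2,1,\dots,1)$, this is bounded by an average of expressions
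$$\frac1M\int\!\!\int\Big|\sum_{\gamma\in N_2(\Z)\backslash\GL_2(\Z)}\phi(d\gamma h)e(e_2\gamma x)\Big|^2\sum_{\substack{0\ne a\in\Z^2\\|ah|\le C/Z}}\ \sum_{b\in\Z}w(Z(ax+b))\,dx\,dh.$$
Here $h\in\GL_2(\Z)\backslash\GL_2(\R)$, $x\in(\R/\Z)^2$, $d=\diag(M,1)$, and $C$ is a constant. The function $\phi$ lies in a bounded subset of $C_c^\infty(N_2\backslash\GL_2(\R),\psi)$, and $w\ge0$ is a fixed Schwartz function with $\hat w$ of compact support. Apply Poisson summation in $b$, integrate over $x$, and unfold. We get
$$\frac1Z\sum_l\hat w\Big(\frac lZ\Big)\sum_{a\ne0}\ \sum_{\gamma:\,e_2\gamma=e_2+la}\frac1M\int_{\substack{N_2(\Z)\backslash\GL_2(\R)\\|ah|\le C/Z}}\phi(dh)\overline{\phi(d\gamma h)}dh.$$

On the support, $h=n(x)\diag(y_1,y_2)\kappa$ with $y_1\asymp1/M$ and $y_2\asymp1$, where $n(x)\in N_2(\R)$ has entry $x$. Hence $0<|a_1|\ll M/Z$. Unfold the sum over $a_2$ in a class modulo $a_1$, and substitute $h\mapsto n(-a_2/a_1)h$. The condition on $h$ becomes $|a_1e_1h|\le C/Z$. So the resulting integral over $\GL_2(\R)$ is $O(M/Z|a_1|)$. In particular, $l=0$ contributes $O(M/Z^3)$.

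For $l\ne0$ put $c=la_1$, $q=1+la_2$ and $\varepsilon=\det\gamma$. Then
$$\gamma\,n(-a_2/a_1)=n(\varepsilon\bar q/c)\begin{pmatrix}&-\varepsilon/c\\c&\end{pmatrix}n(1/c).$$
So the integral depends on $a_2$ only through the factor $e(-M(\varepsilon\bar q+q-1)/c)$. We sum this over the units $q\bmod c$ with $q\equiv1\bmod l$. Write $|a_1|=uv$ with $u\mid l^\infty$ and $(v,l)=1$. By the Chinese remainder theorem and Weil's bound, the sum is $\ll uv^{1/2+\epsilon}(M,v)^{1/2}$. The terms $l\ne0$ thus contribute
$$\ll Z^{-2}\sum_{0<|l|\ll Z}\ \sum_{\substack{uv\ll M/Z\\u\mid l^\infty}}v^{-1/2+\epsilon}(M,v)^{1/2}\ll(MZ)^\epsilon M^{1/2}Z^{-3/2}.\qedhere$$
\end{proof}

\begin{prop}\label{poisson}
If $\theta_{r-2}=0$ is admissible and $M\ll Z^k$, then $\cA_M(Z)\ll M^{1/k+\epsilon}/Z$.
\end{prop}

\begin{proof}
Let $T:=\min(Z,M^{1/k})\asymp M^{1/k}$. By (L1) and (L4),
$$\cN(L_k,1/Z)\ll\frac TZ\cN(L_k,1/T)\ll\frac TZ\big(1+\cN(L_k^*,T)\big).$$
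We have $L_1^*\subset\dots\subset L_k^*$ and $\cN(L_1^*,T)\ll1$. Let $1\le j<k$ and $s=j+1+\epsilon$. The number of vectors of length at most $T$ in $L_{j+1}^*\setminus L_j^*$ is $\ll\sum(T/|x|)^s$, where $x$ runs over the primitive vectors of that set. The kernels of these $x$ are the primitive sublattices of $L_{j+1}$ of rank $j$ not containing $\xi_{j+1}$, and $\covol(\ker x)\asymp|x|/M$.

Since $Y_{j+1}$ is trivial, Proposition \ref{constant-term} with $i=j+1$ applies directly. It bounds the $\mu_{j+1}$-integral of the sum by $(T/M)^sM^{s-1+\epsilon}\ll M^{2\epsilon}$. By Parseval, as in Lemma \ref{chain}, the count has the same integral against $\mu_k$ as against $\mu_{j+1}$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{general} and \ref{density}}

\begin{proof}[Proof of Theorem \ref{general}]
Combine Propositions \ref{reduction} and \ref{short}, noting that $X^{-1}\le\rho\le X$.
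\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=A_r$. We claim that
\begin{equation}\label{shape}
\cA_M(Z)\ll(MZ)^\epsilon M^{1/A}/Z\quad\text{whenever }M^{1/A}\ll Z.
\end{equation}
For $r=4,5,6$ this follows from Proposition \ref{weil}. In general, each term of $E(M,Z)$ has the form $(M^{1/B}/Z)^b$ with $b\ge1$. For the $j$-th term $B=js_j/(s_j-1+2\theta_j)\ge j$, and for the last term $B=j_0+1$. With \eqref{theta}, the values of $B$ are as follows.
$$\begin{array}{l|l}
r=3&2,\ 2\\
r=7&\infty,\ 64/7,\ 42/13,\ 4\\
r=8&\infty,\ 64/7,\ 7/2,\ 4\\
r=9&\infty,\ 64/7,\ 42/11,\ 220/53,\ 5\\
r\ge10&\infty,\ 64/7,\ 21/5,\text{ and then values}\ge220/51
\end{array}$$
The minimum in each row is $A_r$, so Proposition \ref{short} gives \eqref{shape}.

Now $\rho=(n/m)^{1/r}\ge1$, and $\rho m^{1/A}\le n^{1/A}\le X$ because $A\le r$. Proposition \ref{reduction} and \eqref{shape} give
$$|\Delta_X(m,n)-\delta_{m=n}|^2\ll X^\epsilon\rho\cdot\frac{\rho m^{1/A}}X\cdot\frac{n^{1/A}}{\rho X}\le X^\epsilon\frac{n^{2/A}}{X^2}.$$
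This is \eqref{main-1}.

Let $r\ge10$ and $M\le Z^{21/5}$. The second term of $E$ is $M^{7/32}Z^{-2}\le Z^{-1}$. All terms after the third have $B\ge21/5$ and $b\ge3$. So $E(M,Z)\ll Z^{-1}+M^{5/7}Z^{-3}$. Put $E_0:=n^{5/7}X^{-3}$. Since $m^{5/7}\rho^3\le n^{5/7}$, Theorem \ref{general} gives
$$|\Delta_X(m,n)-\delta_{m=n}|^2\ll X^\epsilon\Big(\frac\rho X+E_0\Big)\Big(\frac1X+\frac{E_0}{\rho^2}\Big)\ll X^\epsilon\Big(\frac\rho{X^2}+E_0^2\Big).$$
This is \eqref{main-2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
We argue as in \cite{B, J1}. Let $\nu$ be maximal with $p^\nu\le X^{A_r}$. By \cite[Lemma 4]{B}, if $\nu>r$ then
$$\sum_{0\le a<r}|\lambda_\pi(p^{\nu-a})|^2\gg_pp^{2\nu\theta^p(\pi)}.$$
By \cite{Li}, $\ell(\pi)\ll X^\epsilon$ for cuspidal $\pi$ with $C(\pi)<X$. Using \eqref{J-large} and positivity, the count is $\ll X^{r-1-2A_r\eta+\epsilon}\sum_{a<r}\Delta_X(p^{\nu-a},p^{\nu-a})$. Now apply Theorem \ref{main}.
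\end{proof}

\section{Proof of Theorems \ref{lower} and \ref{full}}

We first prove the decay of $J_X$ that was expected in \cite{J1}.

\begin{lemma}\label{decay}
Let $r\ge2$. Then $J_X(\pi)\ll_B(1+C(\pi)/X)^{-B}$ for every $B$. Moreover, for large $X$,
$$\int_{C(\pi)\le X}\ell(\pi)^{-1}d\mu_\aut(\pi)\asymp X^{r-1}.$$
\end{lemma}

\begin{proof}
Consider $\psi$-equivariant functions $X^{r-1}\phi(h,x,Xc)$, with $\phi$ in a bounded set of smooth functions compactly supported modulo $N_r(\R)$. The function $\phi_X$ is one of them. By Cauchy--Schwarz in $h$, their pairing with a unit Whittaker function is $O(1)$. Right differentiation by $E_{ab}$ preserves this class, except that a factor $X$ appears when $a=r>b$. Hence $X^{-B}D_w^B\phi_X$ is in the class. Integration by parts in \eqref{defn-J} and \eqref{capelli} give the first claim.

The upper bound in the second claim follows from \eqref{J-large}. Together with the first claim, it shows that the $\pi$ with $C(\pi)>KX$ contribute $O(X^{r-1}/K)$ to $\int J_X\ell^{-1}d\mu_\aut\asymp X^{r-1}$. Taking $K$ to be a large constant gives the lower bound.
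\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
In part (b) let $j=1$ and let $\sigma$ be trivial. For $\pi'$ in the generic spectrum of $\PGL_{r-j}(\Z)$ and $t\in\R$, put
$$\pi_t:=\sigma|\det|^{i(r-j)t}\boxplus\pi'|\det|^{-ijt}\in\hat\X_\gen.$$
For an isobaric sum $\pi=\boxplus\,\pi_a$ of cuspidal representations we have
$$\ell(\pi)\asymp\prod_aL(1,\pi_a,\mathrm{Ad})\prod_{a<b}|L(1,\pi_a\times\tilde\pi_b)|^2.$$
This is Shahidi's formula \cite{Sh} combined with the unitarity of the Jacquet integral \cite[Appendix A]{FLO}; see also \cite{J2}. Hence $\ell(\pi_t)\asymp_\sigma\ell(\pi')|L(1+irt,\sigma\times\tilde\pi')|^2$.

This $L$-function has at most $r$ poles with $t$ real. Suppose that $C(\pi')\le c_1X$ with $c_1$ small, and that $t$ is bounded and at distance $\gg1$ from the poles. Then $\ell(\pi_t)\ll X^\epsilon\ell(\pi')$ by \cite{Li}, and $J_X(\pi_t)\gg1$ by \eqref{J-large}. The measure $d\mu_\aut(\pi_t)$ is comparable to $dt\,d\mu_\aut(\pi')$. By positivity, for any finite set $\mathcal M\subset\N$,
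\begin{equation}\label{eisenstein}
\sum_{m,n\in\mathcal M}\Delta_X(m,n)\gg X^{1-r-\epsilon}\int_{C(\pi')\le c_1X}\int\Big|\sum_{m\in\mathcal M}\lambda_{\pi_t}(m)\Big|^2dt\,\frac{d\mu_\aut(\pi')}{\ell(\pi')},
\end{equation}
with $t$ restricted as above. By Lemma \ref{decay} the outer measure has mass $\asymp X^{r-j-1}$.

(a) Let $m=p^\nu$. Then $|\lambda_{\pi_t}(m)|=|\sum_{a\le\nu}\lambda_\sigma(p^a)\lambda_{\pi'}(p^{\nu-a})p^{-iart}|$. The period in $t$ is $2\pi/(r\log p)<10$. So the mean square over any interval of length $10$ is $\gg|\lambda_\sigma(m)|^2$. There is such an interval in $[0,12(r+1)]$ at distance at least $1$ from the poles. Apply \eqref{eisenstein} with $\mathcal M=\{m\}$.

(b) Let $\mathcal M$ be the set of primes in $[X^\alpha,2X^\alpha]$. Take $t\in[0,1/r]$ at distance at least $1/(4r^2)$ from the poles. These $t$ have measure at least $1/(2r)$. We have $\lambda_{\pi_t}(p)=p^{-i(r-1)t}+\lambda_{\pi'}(p)p^{it}$. The phases of the first term vary by less than $\log2$, so its sum over $\mathcal M$ has size $\gg|\mathcal M|$. By Theorem \ref{main} for $r-1$, the sum of the second term has mean square $o(|\mathcal M|^2)$ over $\pi'$, uniformly in $t$. Hence \eqref{eisenstein} is $\gg|\mathcal M|^2X^{-1-\epsilon}$. The terms $\delta_{p=q}$ sum to $|\mathcal M|$, which is of smaller order since $\alpha>1$.
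\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
(a) Proposition \ref{poisson} gives \eqref{shape} with $A=r-1$. The deduction of \eqref{main-1} from \eqref{shape} is unchanged.

(b) Take $m=p^\nu$ and $X=m^{1/A}$ in Theorem \ref{lower}(a). We obtain $\lambda_\sigma(p^\nu)\ll p^{\nu(j/2A+\epsilon)}$ as $\nu\to\infty$. Hence $\sum_\nu\lambda_\sigma(p^\nu)x^\nu=\prod_b(1-\alpha_bx)^{-1}$ converges for $|x|<p^{-j/2A}$. So every Satake parameter satisfies $|\alpha_b|\le p^{j/2A}$.
\end{proof}

\end{document}
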